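\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mc}{mc}
\title{The complexity of approximating the volume\\ of a hyperbolic polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether the randomized polynomial-time volume algorithm of
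Dyer, Frieze and Kannan has an analogue for polytopes in hyperbolic
space $\Hy^n$. For the convex hull of $m\ge2n$ points, we give a
randomized relative approximation algorithm with running time
$\exp(O(\sqrt{n\log(m/n)}))$, up to polynomial factors. The order of
the exponent is optimal under the randomized Gap Exponential Time
Hypothesis. We also locate the boundary of polynomial time. There is a
fully polynomial randomized approximation scheme for polytopes with
$n+O(\sqrt{n\log n})$ vertices, while approximation within a factor two
is NP-hard for $n+n^{a}$ vertices, for every fixed $a>1/2$. The
algorithm allows ideal vertices, and the hard instances lie in a ball
of radius one. The upper bounds rest on two concentration inequalities
that hold in every hyperbolic simplex.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $a_1,\ldots,a_m$ be points of the closed unit ball of $\R^n$,
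$n\ge2$. In the Klein model their hyperbolic convex hull is
$P=\conv(a_1,\ldots,a_m)$, and its hyperbolic volume is
\begin{equation}\label{eq:klein}
 \Vol(P)=\int_P(1-|a|^2)^{-(n+1)/2}\,da .
\end{equation}
The Euclidean volume $\Leb(P)$ can be approximated in randomized
polynomial time \cite{DFK}. So can the volume of a spherical polytope,
which is proportional to the Euclidean volume of a convex cone cut off
by the unit ball. In the remaining geometry of constant curvature the
density in \eqref{eq:klein} is log-convex, and these methods do not
apply. We determine what happens in this case.

\subsection{Main results}

Write $m=n+1+j$, so that $j=0$ for a simplex. Put $E(n,0)=0$ and
\[
 E(n,j)=
 \begin{cases}
  \dfrac{j}{\sqrt n}\sqrt{\log(2n/j)},&1\le j\le n,\\[2mm]
  \sqrt{n\log(2j/n)},&j>n,
 \end{cases}
 \qquad
 E_0(n,j)=
 \begin{cases}
  \dfrac{j}{\sqrt n},&1\le j\le n,\\[2mm]
  E(n,j),&j>n.
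 \end{cases}
\]
All implicit constants, including the degree of $\poly$, are absolute.

\begin{theorem}\label{thm:upper}
Let $a_1,\ldots,a_{n+1+j}$ be rational points of the closed unit ball,
of total bit length $L$, and let $0<\varepsilon,\delta<1/2$. A
randomized algorithm returns a rational $\widehat V$ with
\[
 \Pr\{(1-\varepsilon)\Vol(P)\le\widehat V\le(1+\varepsilon)\Vol(P)\}
 \ge1-\delta,
\]
using at most
$\poly(L,\varepsilon^{-1})\,e^{O(E(n,j))}(1+\log\delta^{-1})$ bit
operations.
\end{theorem}

If $j=O(\sqrt{n\log n})$, then $E(n,j)=O(\log n)$, and the algorithm is
a fully polynomial randomized approximation scheme. The lower bound
starts from bounded-degree gap Max-Cut. This problem and the randomized
Gap Exponential Time Hypothesis (Gap-ETH) are stated in
Section~\ref{sec:lower}.

\begin{theorem}\label{thm:lower}
There is $c>0$ with the following property. If $1\le j\le2^n$ and
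$N\le cE_0(n,j)$, then gap Max-Cut on $N$ vertices reduces, in
deterministic time $\poly(n,j)$, to approximating within a factor two
the volume of the convex hull of $n+1+j$ points in a ball of radius one
in $\Hy^n$.

In particular, fix $a>1/2$ and let $j=\lceil n^a\rceil$. Then this
approximation problem is NP-hard. Under randomized Gap-ETH it has no
randomized algorithm with running time $\poly(L)\,e^{o(E_0(n,j))}$.
\end{theorem}

The exponents in the two theorems agree up to a constant factor when
$j=\Omega(n)$. Thus, under Gap-ETH, the complexity is
$e^{\Theta(\sqrt n)}$ for $2n$ points and $e^{\Theta(\sqrt{n\log n})}$
for $n^2$ points. For $j=o(n)$ a factor $\sqrt{\log(2n/j)}$ remains
between the exponents, and we do not remove it.

\subsection{Prior work}

Goyal and Shetty \cite{GS} asked how much of algorithmic convex geometry
carries over to Riemannian manifolds. They gave a sampling algorithm for
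convex sets in nonnegative curvature. Mangoubi and Smith \cite{MS} had
analyzed geodesic walks in positive curvature. Our theorems answer the
question for volumes of polytopes in constant negative curvature. We
know of no earlier subexponential algorithm or inapproximability result
for this problem.

Benjamini and Eldan \cite{BE} proved that $\Vol(P)$ is at most a constant
times $m$, and Kabluchko and Schange \cite{KS} gave formulas for regular
simplices in every dimension. The volume of a general simplex is a
one-loop Feynman integral \cite{DD,Sch}, and we use this representation.
Its integrand is log-concave in logarithmic coordinates, so a single
simplex is also within reach of log-concave integration \cite{AK}. A
triangulation of $P$, however, can have exponentially many simplices
when $m=2n$. The appendix lists the other techniques that we borrow.

\subsection{Charts and the estimator}

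There is a Klein chart centered at each point $z\in\Hy^n$, and $P$ is a
Euclidean polytope in all of them. Lebesgue measure in the chart at $z$
has density $(\cosh\dist(z,x))^{-(n+1)}$ with respect to hyperbolic
volume. This density never exceeds one, and it is at least
$e^{-(n+1)r^2/2}$ within distance $r$ of $z$. Suppose that $M$ balls of
radius $r$ contain almost all the volume of $P$. Then $\Vol(P)$ can be
recovered from $M$ Euclidean volumes and the mean of a bounded weight,
at a cost polynomial in $M$ and $e^{nr^2}$. It remains to find the
centers.

\subsection{Locating the volume}

Let $x$ be a uniform point of a simplex, and view the vertices in the
chart centered at $x$. We show that the barycentric coordinates of $x$
typically have Euclidean norm $O(n^{-1/2})$, and that the sum of the
vertices typically has norm $O(\sqrt n)$. Both statements hold for every
simplex, so they apply to a triangulation of $P$ that is never computed.

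By the first statement, the average of $k$ uniformly chosen input points,
taken in a suitable chart, lies within $O(k^{-1/2})$ of $x$ with
probability $(2m/n)^{-O(k)}$. Balancing $k\log(2m/n)$ against $n/k$
gives the exponent $\sqrt{n\log(2m/n)}$. When $j$ is small we instead
sample from the $j$ points that are \emph{not} vertices of the simplex.
The second statement then makes $x$ an approximate critical point of a
known function, and we locate it by convex minimization.

\subsection{The hard instances}

A join of $k$ prisms, each over a simplex with $s$ vertices, has $k$
nearly independent coordinates of size about $s/n$. After a linear map,
the density in \eqref{eq:klein} couples them like the spins of an Ising
model at inverse temperature about $s^2/n$. A spin at low temperature
therefore costs about $\sqrt n$ extra vertices.

\subsection{Outline of the algorithm}

\begin{algorithm}\label{alg:main}
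Return zero if $P$ has empty interior. Otherwise move any ideal vertices
slightly inward, and proceed as follows.
\begin{enumerate}
\item Place a net on the segments joining pairs of input points.
\item In the chart at each net point, form averages of random tuples of
input points. These are the centers.
\item If $j\le(n+1)/10$, refine the centers by convex minimization.
\item Estimate the Euclidean volume of $P$ in the chart at each center.
Sample from the mixture of these measures and average the weight
\eqref{eq:weight}.
\item Return the median of $O(1+\log\delta^{-1})$ independent runs.
\end{enumerate}
\end{algorithm}

\paragraph{Organization of the paper.}
Section~\ref{sec:model} fixes the model, and Section~\ref{sec:estimator}
gives the estimator. The concentration inequalities are proved in
Section~\ref{sec:simplex}. Sections~\ref{sec:average}
and~\ref{sec:refine} construct the centers, and Section~\ref{sec:time}
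completes the proof of Theorem~\ref{thm:upper}.
Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}.

\section{The hyperboloid model and preliminary reductions}
\label{sec:model}

Put $d=n+1$. On $\R^d$ let $[x,y]=x_0y_0-x_1y_1-\cdots-x_ny_n$, and let
$\Hy^n=\{x:[x,x]=1,\ x_0>0\}$. Then $\cosh\dist(x,y)=[x,y]$. The tangent
space $T_x=\{w:[x,w]=0\}$ has the Euclidean inner product
$w\cdot w'=-[w,w']$. In the coordinates $X=\rho x$ on the future cone,
\begin{equation}\label{eq:polar}
 \mathrm dX=\rho^{d-1}\,\mathrm d\rho\,\mathrm d\!\Vol(x).
\end{equation}

The \emph{chart at $o\in\Hy^n$} sends $\xi\in T_o$, $|\xi|<1$, to
$(o+\xi)/\sqrt{1-|\xi|^2}$. It takes segments to geodesic segments. The
image of $\xi$ has distance $\operatorname{artanh}|\xi|$ from $o$, and
the length element satisfies
\begin{equation}\label{eq:metric}
 \mathrm ds\le\frac{|\mathrm d\xi|}{1-|\xi|^2}.
\end{equation}

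Let $v_i=(1,a_i)$. The coordinate of the $i$th input point in the chart
at $x$ is
\[
 u_i(x)=\frac{v_i}{[v_i,x]}-x\in T_x,\qquad |u_i(x)|\le1 .
\]
Differentiating in a direction $w\in T_x$ and taking tangential parts
gives
\begin{equation}\label{eq:derivatives}
 \nabla\log[v_i,x]=-u_i,\qquad
 \nabla_wu_i=(u_i\cdot w)u_i-w .
\end{equation}
In particular, $\log[v_i,\cdot]$ is $1$-Lipschitz.

\paragraph{Ideal vertices.}
Discard repeated points, which does not increase $E(n,j)$, and assume
that $P$ has nonempty interior. Let $b\ge2^{-O(L)}$ be the least
Euclidean distance between two input points. For a convex combination
$a=\sum_i\lambda_ia_i$,
\[
 1-|a|^2\ge\frac12\sum_{i,l}\lambda_i\lambda_l|a_i-a_l|^2
 \ge\frac{b^2}2\bigl(1-\max_i\lambda_i\bigr)
 \ge\frac{b^2}4\min_i|a-a_i| .
\]
Since $\frac76\cdot\frac d2\le n-\frac14$, the density in
\eqref{eq:klein} has norm at most $2^{\poly(L)}$ in $L^{7/6}(P)$.
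Contract $P$ by a factor $1-\eta$ about the average of the $a_i$. By
H\"older's inequality, the volume lost is at most
$2^{\poly(L)}\eta^{1/7}$. On the other hand,
$\Vol(P)\ge\Leb(P)\ge2^{-\poly(L)}$. Thus some $\eta$ of bit length
$\poly(L,\log\varepsilon^{-1})$ makes the relative loss at most
$\varepsilon/3$. After adjusting $\varepsilon$ and $L$, we may assume
that every $|a_i|<1$. Then $P$ lies within distance $O(L)$ of the origin.
We write $\mu$ for the uniform probability measure on $P\subset\Hy^n$.

\paragraph{Precision.}
The points $(1+|y|^2,2y)/(1-|y|^2)$, for rational $y$ in the open unit
ball, are rational and dense in $\Hy^n$. All centers constructed below
are within distance $O(L)$ of the origin and are needed only to
inverse-polynomial accuracy. They can therefore be computed with
$\poly(L)$ bits and replaced by rational points of $\Hy^n$. Our
constants leave room for this rounding.

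\paragraph{Euclidean subroutines.}
We use the following results of \cite{DFK,GLS}. Let $K$ be a
full-dimensional convex hull of rational points. In polynomial time one
can find affine coordinates in which $K$ contains the unit ball and lies
in a ball of polynomial radius. In time polynomial in the input length
and $1/\sigma$, one can estimate $\Leb(K)$ with relative error $\sigma$
and failure probability $\sigma$. In the same time one can generate a
rational $\widehat X\in K$, coupled to a uniform $X\in K$ so that
$\Pr\{|\widehat X-X|>\sigma\}\le\sigma$ in those coordinates.

\section{A bounded estimator}
\label{sec:estimator}

\begin{proposition}\label{prop:estimator}
Let $z_1,\ldots,z_M\in\Hy^n$ be rational points of bit length $\poly(L)$.
Suppose that the union of the balls of radius $r$ around them has
$\mu$-measure at least $1-\varepsilon/4$. Then $\Vol(P)$ can be
estimated with relative error $\varepsilon$ and success probability
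$0.9$ in time $\poly(L,M,e^{dr^2},\varepsilon^{-1})$.
\end{proposition}

\begin{proof}
The rational polytope
$K_l=\conv(0,\,v_1/[v_1,z_l],\ldots,v_m/[v_m,z_l])$ is the part of the
cone over $P$ on which $[z_l,X]\le1$. By \eqref{eq:polar}, radial
projection sends Lebesgue measure on $K_l$ to the measure on $P$ with
density $d^{-1}[z_l,x]^{-d}$. Put
\[
 q(x)=\sum_{l=1}^M[z_l,x]^{-d},\qquad
 Z=\int_Pq\,\mathrm d\!\Vol=d\sum_l\Leb(K_l)\le M\Vol(P).
\]
Choose $l$ with probability proportional to $\Leb(K_l)$, and project a
uniform point of $K_l$. The resulting point $x$ has density $q/Z$.

Fix a rational $\kappa$ between $\frac12e^{-dr^2/2}$ and $e^{-dr^2/2}$,
and define
\begin{equation}\label{eq:weight}
 W(x)=\frac{\kappa}{\max\{q(x),\kappa\}}\in(0,1].
\end{equation}
Since $\cosh r\le e^{r^2/2}$, we have $q\ge\kappa$ on the union of the
balls. Hence
\[
 (1-\varepsilon/4)\Vol(P)\le
 \frac Z\kappa\,\E W=\int_P\min\{1,q/\kappa\}\,\mathrm d\!\Vol
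 \le\Vol(P).
\]
In particular $\E W\ge\kappa/(2M)$. As
$\operatorname{Var}W\le\E W$, Chebyshev's inequality shows that
$O(M\kappa^{-1}\varepsilon^{-2})$ samples give the mean with relative
error $\varepsilon/10$ and probability $0.99$.

Now replace each $\Leb(K_l)$, both in $Z$ and in the mixture, by an
estimate with relative error $\sigma$. This changes $Z\,\E W$ by a
factor in $[1-\sigma,1+\sigma]$. To account for discretization, use the
rounded coordinates of $K_l$. Except with probability $d\sqrt\sigma$, a
uniform $X$ lies in $(1-\sqrt\sigma)K_l$, and then the ball of radius
$\sqrt\sigma$ around $X$ lies in $K_l$. If $|\widehat X-X|\le\sigma$,
every nonnegative concave function on $K_l$ changes by a factor in
$[1-\sqrt\sigma,1+\sqrt\sigma]$ from $X$ to $\widehat X$. This applies
to $\sqrt{[X,X]}$ and to each $[z_{l'},X]$. Thus $q$ and $W$ change by a
factor $1+O(d\sqrt\sigma)$. A choice of $\sigma$ that is inverse
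polynomial in $d$, $M$ and the number of samples makes all these errors
and failure probabilities small enough.
\end{proof}

\section{Concentration in a hyperbolic simplex}
\label{sec:simplex}

In this section $v_1,\ldots,v_d$ are the vertices of a nondegenerate
simplex. For an interior point $x$, let $p=(p_1,\ldots,p_d)$ be the
barycentric coordinates of $x$ in its own chart, and let $g$ be the sum
of the vertices in that chart:
\[
 \sum_ip_i=1,\qquad\sum_ip_iu_i(x)=0,\qquad g=\sum_iu_i(x).
\]

\begin{proposition}\label{prop:concentration}
Let $x$ be uniform in the simplex. For every $t\ge0$,
\begin{equation}\label{eq:tails}
 \Pr\bigl\{d|p|^2>16e^{t/\sqrt d}\bigr\}\le e^{-t},\qquad
 \Pr\bigl\{|g|^2>4d(1+t)\bigr\}\le e^{-t}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{An integration-by-parts identity.}
For $y\in\R^d$ put $X=\sum_ie^{y_i}v_i$, $\rho=\sqrt{[X,X]}$ and
$x=X/\rho$. This identifies $\R^d/\R(1,\ldots,1)$ with the interior of
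the simplex. By \eqref{eq:polar}, hyperbolic volume has density
proportional to $f=e^{y_1+\cdots+y_d}\rho^{-d}$ on the quotient.

We have $p_i=e^{y_i}[v_i,x]/\rho$ and $e^{y_i}v_i/\rho=p_i(x+u_i)$.
Writing $\partial_i=\partial/\partial y_i$, we get
\[
 \partial_i\log\rho=p_i,\qquad\partial_ix=p_iu_i,\qquad
 \partial_i\log f=1-d\,p_i .
\]
By \eqref{eq:derivatives}, the matrix $J_{il}=\partial_ip_l$ is
\begin{equation}\label{eq:J}
 J_{il}=\delta_{il}p_i-p_ip_l(1+u_i\cdot u_l),
 \qquad\text{so}\qquad J\preceq\diag(p).
\end{equation}
Let $c_1,\ldots,c_d$ be smooth functions on the quotient that are
bounded and have bounded first derivatives. Both $c_if$ and
$\partial_i(c_if)$ are integrable, so the latter has integral zero.
Therefore
\begin{equation}\label{eq:stein}
 \E\sum_i(d\,p_i-1)c_i=\E\sum_i\partial_ic_i .
\end{equation}
We shall also use the following consequence of the convexity of
$z\log z$. For bounded $Y$,
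\begin{equation}\label{eq:entropy}
 \E Ye^Y\le A\,\E e^Y
 \quad\Longrightarrow\quad \E e^Y\le e^A
 \quad\Longrightarrow\quad\Pr\{Y>A+t\}\le e^{-t}.
\end{equation}

\emph{The barycentric coordinates.}
Take $Y=d|p|/2$ and $c_i=e^Yp_i/|p|$, noting that $|p|\ge d^{-1/2}$.
The sum on the left of \eqref{eq:stein} is $e^Y(2Y-1/|p|)$. The Hessian
$D$ of the norm at $p$ satisfies $0\preceq D\preceq I/|p|$. By
\eqref{eq:J} and $\sum_ip_i^3\le|p|^3$,
\[
 \sum_i\partial_ic_i
 =e^Y\Bigl(\tr(JD)+\frac d2\,\frac{p^{\mathsf T}Jp}{|p|^2}\Bigr)
 \le e^Y\Bigl(\frac1{|p|}+Y\Bigr).
\]
Hence \eqref{eq:entropy} applies with $A=2\sqrt d$. Outside an event of
probability $e^{-t}$,
\[
 d|p|^2\le16\Bigl(1+\frac t{2\sqrt d}\Bigr)^2\le16e^{t/\sqrt d}.
\]

\emph{The sum of the vertices.}
Take $Y=|g|^2/(4d)$ and $c_i=e^Yu_i\cdot g$. Since $\sum_ip_iu_i=0$, the
sum on the left of \eqref{eq:stein} is $-e^Y|g|^2$. By
\eqref{eq:derivatives}, $\nabla_wg=-Hw$, where
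$H=\sum_l(I-u_l\otimes u_l)$ satisfies $0\preceq H\preceq dI$. Using
$|g|\le d$, we find
\begin{align*}
 -\partial_ic_i
 &=p_ie^Y\Bigl((1-|u_i|^2)\,u_i\cdot g+u_i\cdot Hu_i
   +\frac{(u_i\cdot g)(g\cdot Hu_i)}{2d}\Bigr)\\
 &\le p_ie^Y\bigl(2d+|g|^2/2\bigr).
\end{align*}
Summing over $i$ gives $\E e^Y|g|^2\le4d\,\E e^Y$. Thus
\eqref{eq:entropy} applies with $A=1$.
\end{proof}

For the analysis, fix a triangulation of $P$ whose vertices are input
points. Almost every $x\in P$ is interior to one simplex, and we define
$p$ and $g$ with respect to that simplex. Conditioning on the simplex
shows that \eqref{eq:tails} holds for $x\sim\mu$.

\section{Centers by random averaging}
\label{sec:average}

Fix an integer $t\ge1$ and put
\[
 \Lambda=\log(120m/d)+t/\sqrt d .
\]

\begin{lemma}\label{lem:average}
For each integer $k\ge200$, one can construct in time
$\poly(L,k,t)\,e^{k\Lambda}$ a random list of centers with the following
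property. If $x\sim\mu$ is independent of the list, then $x$ is within
distance $6/\sqrt k$ of a center with probability at least $1-2e^{-t}$.
\end{lemma}

\begin{proof}
Choose a set $\mathcal O$ of $O(m^2L)$ points such that every point of
every segment joining two input points is within distance $0.1$ of
$\mathcal O$. For each $o\in\mathcal O$, draw
$\lceil4te^{k\Lambda}\rceil$ independent uniform tuples
$(i_1,\ldots,i_k)\in\{1,\ldots,m\}^k$. For each tuple, list the point
whose coordinate in the chart at $o$ is
$\bar\xi=k^{-1}\sum_lu_{i_l}(o)$.

Fix $x$ with $d|p|^2\le16e^{t/\sqrt d}$. By \eqref{eq:tails}, it
suffices to show that the list misses $x$ with probability at most
$e^{-t}$.

We first find $o\in\mathcal O$ with $\dist(o,x)\le1$. Since
$|\sum_ip_iu_i(x)|^2=0$, there are indices $i,l$ with
$u_i(x)\cdot u_l(x)\le0$. The midpoint of these vectors has norm at most
$1/\sqrt2$. So $x$ is within distance
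$\operatorname{artanh}(1/\sqrt2)<0.9$ of one of the segments.

Let $\xi$ be the coordinate of $x$ in the chart at $o$. From
$x=\sum_ip_iv_i/[v_i,x]$ we obtain
\[
 \xi=\sum_i\lambda_iu_i(o),\qquad
 \lambda_i=\frac{p_i[v_i,o]}{[v_i,x][x,o]}\le e\,p_i,\qquad
 \sum_i\lambda_i=1 .
\]
Here we used that $\log[v_i,\cdot]$ is $1$-Lipschitz. Since
$16e^2<120$, it follows that $m|\lambda|^2\le e^\Lambda$.

Let $\mathcal A$ be the set of tuples with
$|\bar\xi-\xi|\le\sqrt{2/k}$. If the indices are drawn independently
from $\lambda$, then $\E|\bar\xi-\xi|^2\le1/k$. The inequalities of
Markov and Cauchy--Schwarz give
\[
 \frac12\le\lambda^{\otimes k}(\mathcal A)
 \le|\mathcal A|^{1/2}|\lambda|^k,
 \qquad\text{so}\qquad
 \frac{|\mathcal A|}{m^k}\ge\frac14e^{-k\Lambda}.
\]
Thus some tuple drawn for $o$ lies in $\mathcal A$, except with
probability $e^{-t}$. For that tuple, both $\xi$ and $\bar\xi$ have norm
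at most $\tanh1+0.1<0.862$. By \eqref{eq:metric}, their hyperbolic
distance is at most $5.6/\sqrt k$.
\end{proof}

\section{Centers by convex minimization}
\label{sec:refine}

\begin{lemma}\label{lem:refine}
Suppose that $j\le d/10$, and let $k\ge1$ be an integer. One can
construct in time $\poly(L,k,e^t)\,(m/j)^k$ a random list of centers with
the following property. With probability at least $1-4e^{-t}$, an
independent $x\sim\mu$ is within distance $13R/d$ of a center, where
\[
 R=2\sqrt{d(1+t)}+j\sqrt{2/k}.
\]
For $j=0$ the factor $(m/j)^k$ is omitted.
\end{lemma}

\begin{proof}
\emph{Weights.}
If $j\ge1$, draw $\lceil2t(m/j)^k\rceil$ independent uniform tuples from
$\{1,\ldots,m\}^k$. To each tuple attach the weights
\[
 w_i=1-\frac jk\,\#\{l:i_l=i\}\qquad(1\le i\le m).
\]
If $j=0$, use only the weights $w_i=1$. In either case
\[
 w_i\le1,\qquad\sum_iw_i=d,\qquad\sum_i|w_i|\le m+j\le1.2\,d .
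\]
Fix $x$ with $|g|^2\le4d(1+t)$. Let $\mathcal J$ be the set of the $j$
indices that are not vertices of its simplex. For $j\ge1$,
\[
 \sum_{i=1}^mw_iu_i(x)
 =g+\Bigl(\sum_{i\in\mathcal J}u_i(x)-\frac jk\sum_lu_{i_l}(x)\Bigr).
\]
For a uniform tuple from $\mathcal J^k$, the expression in parentheses
has mean square at most $j^2/k$. A uniform tuple from
$\{1,\ldots,m\}^k$ therefore satisfies
\begin{equation}\label{eq:critical}
 \Bigl|\sum_iw_iu_i(x)\Bigr|\le R
\end{equation}
with probability at least $\frac12(j/m)^k$. Hence one of our weight
vectors satisfies \eqref{eq:critical}, except with probability $e^{-t}$.
For $j=0$, \eqref{eq:critical} is immediate.

\emph{Convex slices.}
Apply Lemma~\ref{lem:average} with tuple length $120^2$. Since
$m\le1.1\,d$, this takes time $\poly(L,e^t)$, and the resulting radius
is $0.05$. For each point $o$ on that list, write $b_i=u_i(o)$ and
$S=\sum_{i=1}^mb_i\otimes b_i$. Let $s_1$ be the largest eigenvalue of
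$S$, and compute a unit vector $\nu\in T_o$ with
$\nu\cdot S\nu\ge s_1-d/10$. Since $\tr S\le m$, each unit vector
$\theta\perp\nu$ satisfies
\[
 \theta\cdot S\theta\le\min\{s_1,\ m-s_1+d/10\}\le0.6\,d .
\]
In the chart at $o$, the function $\sum_iw_i\log[v_i,\cdot]$ is, up to
an additive constant,
\[
 F(\xi)=\sum_iw_i\log(1-b_i\cdot\xi)-\frac d2\log(1-|\xi|^2).
\]
On the ball $|\xi|\le0.1$, the Hessian of $F$ has norm at most
$1.2\,d/0.81+1.04\,d\le3d$. For unit $\theta\perp\nu$, the bound
$w_i\le1$ gives
\[
 \theta\cdot\nabla^2F(\xi)\theta
 \ge d-\frac{\theta\cdot S\theta}{0.81}\ge\frac d4 .
\]
Thus $F$ is $(d/4)$-strongly convex on every slice
$\{\xi:|\xi|\le0.1,\ \xi\cdot\nu=h\}$. For each $o$, each weight vector,
and each $h\in(20d)^{-1}\mathbb Z$ with $|h|\le0.08$, compute the
minimizer of $F$ on this slice to within $1/(2d)$, for instance by the
ellipsoid method \cite{GLS}. These points are the centers.

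\emph{Accuracy.}
By \eqref{eq:tails} and Lemma~\ref{lem:average}, with probability at
least $1-4e^{-t}$ there are listed $o$ and $w$ such that
$\dist(o,x)\le0.05$ and \eqref{eq:critical} holds. Let $\xi$ be the
coordinate of $x$ at $o$. Equations \eqref{eq:metric},
\eqref{eq:derivatives} and \eqref{eq:critical} give
$|\nabla F(\xi)|\le2R$. Move $\xi$ parallel to $\nu$, by at most
$1/(20d)$, to a point $\xi'$ of one of the slices. Then
$|\nabla F(\xi')|\le3R$. If $\xi_*$ is the minimizer on that slice,
strong convexity and optimality give
\[
 \frac d4|\xi'-\xi_*|^2
 \le\bigl(\nabla F(\xi')-\nabla F(\xi_*)\bigr)\cdot(\xi'-\xi_*)
 \le\nabla F(\xi')\cdot(\xi'-\xi_*).
\]
So $|\xi'-\xi_*|\le12R/d$. Since $R\ge2$, the lemma follows from
\eqref{eq:metric}.
\end{proof}

\section{The running time}
\label{sec:time}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $t=\lceil\log(400/\varepsilon)\rceil$. For either list of centers,
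the expected $\mu$-measure of the uncovered set is at most
$\varepsilon/100$. With probability at least $0.96$, that measure is at
most $\varepsilon/4$. Proposition~\ref{prop:estimator} then shows that
one run succeeds with probability at least $0.86$. By Hoeffding's
inequality, the median of $O(1+\log\delta^{-1})$ runs fails with
probability at most $\delta$. It remains to choose $k$ so that the
number $M$ of centers and the radius $r$ satisfy
\begin{equation}\label{eq:goal}
 \log M+dr^2=O\bigl(E(n,j)+\log L+t\bigr).
\end{equation}

If $j>d/10$, use Lemma~\ref{lem:average} with
$k=200+\lceil\sqrt{d/\Lambda}\,\rceil$. Then
\[
 k\Lambda+dr^2=O\bigl(\Lambda+\sqrt{d\Lambda}\bigr),\qquad
 \sqrt{d\Lambda}\le\sqrt{d\log(120m/d)}+\sqrt d+t .
\]
In this range $\sqrt{d\log(120m/d)}=O(E(n,j))$, and
$\Lambda=O(\log L+t)$. This proves \eqref{eq:goal}.

If $1\le j\le d/10$, use Lemma~\ref{lem:refine} with
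$k=\lceil j/\sqrt{d\log(m/j)}\,\rceil$. Here
$dr^2=O(t+j^2/(kd))$, and
\[
 k\log(m/j)+\frac{j^2}{kd}\le\log m+2j\sqrt{\frac{\log(m/j)}d}
 \le\log m+2E(n,j),
\]
because $m\le2n$. For $j=0$ take $k=1$. In both cases \eqref{eq:goal}
holds.
\end{proof}

\section{The lower bound}
\label{sec:lower}

\subsection{Gap Max-Cut}

Let $\mc(G)$ be the size of a maximum cut of a graph $G$. An instance of
\emph{gap Max-Cut} consists of an integer $K$ and a graph $G$ with $N$
vertices and maximum degree at most $\Delta$. One must distinguish
$\mc(G)\ge K$ from $\mc(G)\le K-2\gamma N$. For suitable constants
$\Delta$ and $0<\gamma<1$, this problem is NP-hard, by the PCP theorem
\cite{ALMSS} and the linear-size reductions of \cite{PY}.

Randomized Gap-ETH \cite{Dinur,MR} asserts that, for some
$c_0,\gamma_0>0$, no randomized algorithm running in time $O(2^{c_0N})$
distinguishes satisfiable 3-CNF formulas with $N$ clauses from those in
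which every assignment violates at least $\gamma_0N$ clauses. By the
same reductions, it implies that gap Max-Cut, for suitable constants,
has no randomized algorithm with running time $2^{o(N)}$. We fix such
constants $\Delta,\gamma$. We shall add at most $N$ isolated vertices to
$G$. In terms of the new value of $N$, the gap is then at least
$\gamma N$.

\subsection{A join of prisms}

Let $k,\ell,s$ be positive integers with $N=k\ell$ and $N+ks\le n$.
Write points of $\R^n$ as $(\xi,w)\in\R^N\times\R^{n-N}$. Split $\xi$
into blocks $\xi_1,\ldots,\xi_k\in\R^\ell$. Choose $k$ disjoint groups
of $s$ coordinates of $w$, and let $S_b$ be the sum of the coordinates
in group $b$. Define
\[
 Q=\Bigl\{(\xi,w):\ w\ge0,\quad\sum_iw_i\le1,\quad
 \|\xi_b\|_\infty\le S_b\ \ (1\le b\le k)\Bigr\}.
\]
This is the convex hull of the origin, the points $(0,e_i)$ for
ungrouped $i$, and the points $(\xi,e_i)$ in which $i$ is in group $b$,
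$\xi_b\in\{\pm1\}^\ell$, and the other blocks vanish. There are at most
\begin{equation}\label{eq:count}
 n+1+ks(2^\ell-1)
\end{equation}
such points.

A uniform point of $Q$ has $\xi_b=S_b\zeta_b$, where $\zeta$ is uniform
in $[-1,1]^N$ and independent of $w$. The density of $w$ is proportional
to $\prod_bS_b^\ell$. Hence $(S_1,\ldots,S_k,1-\sum_bS_b)$ is Dirichlet
with parameters $(\alpha,\ldots,\alpha,d-k\alpha)$, where
$\alpha=s+\ell$. The Dirichlet integral also gives
\[
 \Leb(Q)=\frac{2^N}{n!}\Bigl(\frac{(s+\ell-1)!}{(s-1)!}\Bigr)^k .
\]

\begin{lemma}\label{lem:dirichlet}
With $\omega=\alpha/d$, we have
$\E\exp\bigl(\frac d{16}\sum_{b=1}^k(S_b-\omega)^2\bigr)\le3^k$.
\end{lemma}

\begin{proof}
Realize the Dirichlet vector by normalizing independent gamma variables
$\Gamma_1,\ldots,\Gamma_{k+1}$. Their sum has mean $d$ and is
independent of the normalized vector. Therefore
$\E[\Gamma_b/d\mid S_1,\ldots,S_k]=S_b$. Let $h(u)=u^2$ for $|u|\le1$
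and $h(u)=2|u|-1$ otherwise. This function is convex. By Jensen's
inequality, the expectation in the lemma is at most
\[
 \Bigl(\E\exp\Bigl[\frac d{16}\,
 h\Bigl(\frac{\Gamma_1-\alpha}d\Bigr)\Bigr]\Bigr)^k
 \le(\E e^{\Xi/8})^k,\qquad
 \Xi=\min\Bigl\{\frac{(\Gamma_1-\alpha)^2}d,\ |\Gamma_1-\alpha|\Bigr\}.
\]
The Chernoff bound
$\Pr\{|\Gamma_1-\alpha|\ge u\}\le2e^{-u^2/(2\alpha+2u)}$ and the
inequality $\alpha\le d$ give $\Pr\{\Xi\ge y\}\le2e^{-y/4}$. Integration
gives $\E e^{\Xi/8}\le3$.
\end{proof}

\subsection{The volume estimate}

Let $\mathcal L$ be the Laplacian of $G$, and fix the constants
\[
 B=2\Delta+2,\qquad\eta=\frac\gamma{8B},\qquad\theta=\frac\eta{32}.
\]
In polynomial time, compute a rational symmetric matrix $T$ and a
rational $\tau>0$ with
\[
 \|T^2-(I+\mathcal L)\|\le\eta,\qquad
 \frac\theta{4B\ell}\le\tau^2\le\frac\theta{B\ell}.
\]
Then $T$ is invertible and $\|T\|^2\le B$. Let $P$ be the image of $Q$
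under $(\xi,w)\mapsto(\tau T\xi,w/d)$. Its Euclidean volume is a known
rational number. Every $a\in P$ satisfies
$|a|^2\le\theta+d^{-2}$, which is at most $\eta/2$ once $n$ exceeds an
absolute constant. In particular, $P$ lies in a hyperbolic ball of
radius one.

\begin{proposition}\label{prop:gap}
Put $\beta=d\omega^2\tau^2/2$. There is an absolute constant $C_0$ such
that, if $n\ge C_0$ and $s\ge C_0\sqrt{\ell d}$, then $\beta\gamma\ge6$
and
\[
 \Bigl|\log\frac{\Vol(P)}{\Leb(P)}-\beta\bigl(N+4\mc(G)\bigr)\Bigr|
 \le\beta\gamma N .
\]
\end{proposition}

\begin{proof}
We have $\beta\ge\theta s^2/(8B\ell d)$. Choose $C_0$ so that
\begin{equation}\label{eq:beta}
 \beta\gamma\ge6+2\log(2/\eta).
\end{equation}
Let $A$ be the maximum of $|T\zeta|^2$ on $[-1,1]^N$. It is attained at
a sign vector $\zeta^*$. On a sign vector, the form $I+\mathcal L$
equals $N$ plus four times the size of the corresponding cut. Hence
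\[
 |A-N-4\mc(G)|\le\eta N,\qquad A\le BN .
\]
By \eqref{eq:klein}, the ratio $\mathcal R=\Vol(P)/\Leb(P)$ is
$\E(1-|a|^2)^{-d/2}$, with $a$ Euclidean uniform in $P$. For
$0\le u\le\eta/2$ we have $u\le-\log(1-u)\le(1+\eta)u$.

For the lower bound, restrict to $\|\zeta-\zeta^*\|_\infty\le\eta$. This
event has probability $(\eta/2)^N$, and on it
$|T\zeta|^2\ge A-2\eta BN$. Since $\E[\xi\mid\zeta]=\omega\zeta$,
Jensen's inequality gives
\[
 \log\mathcal R\ge\log\E e^{\beta|T\zeta|^2}
 \ge\beta A-2\eta B\beta N-N\log(2/\eta).
\]

For the upper bound, note that
$|\tau T(\xi-\omega\zeta)|^2\le\theta\sum_b(S_b-\omega)^2$. The
inequality $|y+z|^2\le(1+\eta)|y|^2+(1+\eta^{-1})|z|^2$ gives
\[
 \frac d2(1+\eta)|a|^2
 \le(1+\eta)^2\beta A+\frac{2\theta}\eta\,d\sum_b(S_b-\omega)^2+1 .
\]
As $2\theta/\eta=1/16$, Lemma~\ref{lem:dirichlet} yields
\[
 \log\mathcal R\le\beta A+3\eta B\beta N+k\log3+1 .
\]
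The total error is thus at most
$4\eta B\beta N+N(3+\log(2/\eta))$. By the choice of $\eta$ and by
\eqref{eq:beta}, each of these two terms is at most $\beta\gamma N/2$.
\end{proof}

\subsection{Choice of parameters}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Proposition~\ref{prop:gap}, the two cases of gap Max-Cut give values
of $\log\Vol(P)$ on opposite sides of a known interval of length
$2\beta\gamma N\ge12$. An approximation within a factor two therefore
decides the instance. We take $s=\lceil C_0\sqrt{\ell d}\rceil$. It
remains to choose $\ell$ so that
\begin{equation}\label{eq:fit}
 k\ell+ks\le n,\qquad ks(2^\ell-1)\le j .
\end{equation}
By \eqref{eq:count} we then have at most $n+1+j$ points, and we repeat
points to reach that number. Note that $1\le N\le cE_0(n,j)\le cn$. So
$n\ge C_0$ if $c$ is small.

If $j\le4n$, take $\ell=1$ and $k=N$. Then
$ks=O(N\sqrt n)=O(c\min\{j,n\})$, and \eqref{eq:fit} holds for small $c$.

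If $j>4n$, take $\ell=\min\{N,\lfloor\log_2(j/n)\rfloor\}$ and
$k=\lceil N/\ell\rceil$. Add isolated vertices until $G$ has
$k\ell\le2N$ vertices. Then $ks=O(N\sqrt{n/\ell})$. This is
$O(\sqrt c\,n)$ if $\ell=N$, and $O(cn)$ otherwise. For small $c$ the
first condition in \eqref{eq:fit} holds. The second follows from
$2^\ell\le j/n$.

Finally let $j=\lceil n^a\rceil$ with $a>1/2$. Given a large $N$, take
the least $n$ with $cE_0(n,j)\ge N$. Then $n$ is polynomial in $N$ and
$E_0(n,j)=O(N)$. This gives both NP-hardness and the bound under Gap-ETH.
\end{proof}

The polytope $Q$ is defined by $n+1+N$ inequalities. Taking $k=1$,
$\ell=N$, and $n$ a large constant multiple of $N$, we also obtain a
bound for polytopes given by their facets. Under randomized Gap-ETH,
their volume cannot be approximated within a factor two in time
$\poly(L)\,2^{o(n)}$, even when there are at most $2n$ facets.

\appendix
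\section{Comparison with earlier methods}

\paragraph{Bounded weights.}
The mixture estimator of Section~\ref{sec:estimator} is a truncated form
of multiple importance sampling \cite{VG}. Narayanan \cite{Nar},
extending work of Narayanan and Roy, approximates mixed volumes by the
same general scheme. There too, a change of coordinates makes the target
a large fraction of the volume of a convex body, and that fraction is
written as the mean of a weight in $[0,1]$. For mixed volumes one
scaling is used. In hyperbolic space the number of charts governs the
complexity.

\paragraph{Sparse averages and barycenters.}
Approximating a convex combination by an average of $k$ random terms is
Maurey's empirical method \cite{Pis}. A direct enumeration of the
averages costs $m^k$. The first inequality of
Proposition~\ref{prop:concentration} replaces $m$ by $O(m/n)$, which is
what makes the exponent sharp for $m=O(n)$. For ideal vertices, the zero
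of the vector field $g$ is the conformal barycenter of Douady and Earle
\cite{DE}. The use of an identity such as \eqref{eq:stein} to bound
exponential moments is familiar from Stein's method \cite{Cha}.

\paragraph{Ising models.}
Reading a maximum cut from a low-temperature partition function is
standard. Jain, Koehler and Risteski \cite{JKR} combine it with Gap-ETH
to obtain tight bounds for approximating Ising free energies. The
additional step in Section~\ref{sec:lower} is to realize such a partition
function as a hyperbolic volume with few vertices.

\end{document}
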